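\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\newcommand{\eps}{\epsilon}
\newcommand{\A}{\mathcal{A}}
\newcommand{\G}{\widehat{G}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tv}{d_{\mathrm{TV}}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\cyc}{cyc}
\renewcommand{\phi}{\varphi}

\title{Reconstruction of Mostly Hidden Markov Random Fields:\\
Random Graphs at Every Temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Known algorithms for reconstructing a discrete Markov random field with cycles
and hidden vertices need either that the hidden vertices form small clusters or
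that the measure has correlation decay. We show that on a random sparse graph
neither is needed. Consider a pairwise field, such as an Ising spin glass or a
Potts model, at any fixed temperature on a random graph with $n$ vertices and
degrees between $3$ and $d$. Only a random fraction $p$ of the vertices is ever
observed, each through an unknown nonsingular channel. For all fixed
$p,\eta>0$ we give a polynomial time algorithm which, from $O(\log n)$ samples,
reconstructs the graph, hidden vertices included, up to an error of $\eta n$
vertices. The number of samples is optimal up to a constant factor. The
reconstruction is exact if the graph has no short cycles and the observed set
is enlarged to come within bounded distance of every vertex.

The main step is a structural result. After conditioning on boundedly many
distant spins, \emph{every} bounded set of vertices is distributed approximately
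as in the model on its own neighborhood with independent boundary fields.
Results of this kind were previously known for typical vertices.
\end{abstract}

\section{Introduction}
We study the reconstruction of the graph of a Markov random field from
independent samples when most of the variables are hidden. Bresler, Mossel and
Sly~\cite{BMS} showed that a fully observed non-degenerate field of bounded
degree can be reconstructed from $O(\log n)$ samples, however strong its
interactions. They also asked whether missing vertices can be detected and
placed in the graph, and did so for missing vertices at mutual distance at least
three. Their method conditions on a small observed set that separates a vertex
from the rest of the graph. When the hidden vertices percolate, such a set
typically does not exist. At low temperature the rest of the graph cannot be
ignored either, since distant vertices may be as strongly correlated as nearby
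ones. In this paper we treat both difficulties together.

\subsection{Our Results}
The graph is chosen uniformly with prescribed degrees between $3$ and $d$. The
edge potentials are arbitrary bounded nonsingular matrices, fixed before the
graph is drawn. Nothing is assumed about their signs or about the phase of the
system.

Theorem~\ref{t:main} is our main result. It gives a polynomial time algorithm
using $O(\log n)$ samples, whose error is controlled by the number of short
cycles and the number of vertices far from all observed ones.
Corollary~\ref{c:main} draws two conclusions.
\begin{itemize}
\item If each vertex is observed with a fixed probability $p>0$, however small,
the graph is recovered up to $\eta n$ vertices, for any fixed $\eta>0$.
\item Suppose that every vertex is within distance $r$ of the observed set, and
that this set contains a random subset of polynomially small density. If the
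graph is conditioned to have girth above a constant $g(r)$, it is recovered
exactly.
\end{itemize}
In both cases the observations may be noisy, with a different unknown channel
at every vertex. Theorem~\ref{t:lower} shows that $\Omega(\log n)$ samples are
necessary even for approximate recovery.

The algorithm is simple. For each pair or quadruple of observed vertices it
conditions on other observed vertices until no small set carries appreciable
further information. It then applies the determinant tests used for
phylogenetic trees. The conditioning set does not separate anything in the
graph. It works because it captures the long range dependence, after which the
conditional law is close to that of a Markov field on a forest. This follows from
Theorem~\ref{t:pin}, a structural result about the measure that holds
simultaneously for all bounded sets of vertices.

The result is qualitative in the parameters other than $n$. The constant in the
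sample bound and the exponent of the running time, as given by our proof, are
towers of exponentials.

\subsection{Related Work}
For fully observed models the running time of~\cite{BMS} was greatly improved
in~\cite{Bre,VMLC,KM,HKM}. With hidden vertices there are hardness results in
the worst case~\cite{BMV,BKM}, while latent trees are well
understood~\cite{Steel,ESSW,Mos}.

For graphs with cycles the closest work is that of Anandkumar and
Valluvan~\cite{AV}. They recover latent graphs of large girth by piecing
together local trees, as we do. They assume correlation decay, which for the
Ising model is their condition $d\tanh\beta_{\max}<1$. In that regime their
algorithm has far better constants than ours and does not need a random graph.
Bresler, Koehler and Moitra~\cite{BKM} allow long range correlations. They learn
the field induced on the observed vertices of a ferromagnetic Ising model when
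its Markov blankets are bounded, and they remark on the difficulty of finding
any other natural learnable class without ferromagneticity. See~\cite{Goel,BB}
for further results on restricted Boltzmann machines, and~\cite{MMS} for
learning to sample from partially observed fields at high temperature. The
table compares the settings.

\medskip
\noindent
\begin{tabular}{|l|c|c|c|c|}\hline
{\bf Method} & \cite{BMS} & \cite{AV} & \cite{BKM} & {\bf Here}\\ \hline\hline
Hidden vertices may percolate & X & $\surd$ & X & $\surd$\\ \hline
No correlation decay needed & $\surd$ & X & $\surd$ & $\surd$\\ \hline
Not only ferromagnets & $\surd$ & $\surd$ & X & $\surd$\\ \hline
Hidden vertices recovered & $\surd$ & $\surd$ & X & $\surd$\\ \hline
Graph & no triangles & large girth & any & random\\ \hline
\end{tabular}
\medskip

The idea that conditioning on (``pinning'') a few random spins decorrelates
most pairs is due to Montanari~\cite{Mon} and Raghavendra and Tan~\cite{RT}.
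Coja-Oghlan and Perkins~\cite{CP1,CP2} used it to decompose Gibbs measures on
random graphs into Bethe states. In a Bethe state the neighborhoods of all but
a small fraction of the vertices have nearly independent boundary conditions,
and all but a small fraction of the pairs are nearly independent. This does not
suffice for reconstruction, where $O(n)$ nearby pairs must be found among $n^2$
and the pins must be chosen from the data. Theorem~\ref{t:pin} removes the
exceptional vertices and pairs by letting the pins depend on the set under
study.

We use several other known devices. The switching of the boundary edges of a
ball is the local resampling of~\cite{BHY}. The greedy search for informative
sets follows~\cite{Bre,HKM}, with set sizes that grow as in the strong
regularity lemma~\cite{AFKS}. Inverting the noise to obtain unbiased estimators
appears in~\cite{GKK}. The determinant tests are from~\cite{Steel,ESSW}.

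\section{Preliminaries}
Fix integers $d\ge3$ and $q\ge2$ and real numbers $0<\alpha\le1$ and
$\lambda\ge2q$. All constants may depend on these four parameters. Let $\A$ be
an alphabet of size $q$ and let $V=\{1,\dots,n\}$, with $n$ large.

\begin{definition}
A $q\times q$ matrix is \emph{admissible} if its entries lie in $[1,\lambda]$
and its determinant has absolute value at least $\alpha$. A
\emph{specification} consists of an admissible matrix
$\psi_{uv}=\psi_{vu}^{\mathsf T}$ for all distinct $u,v\in V$ and, for every
$v\in V$, a function $\phi_v\colon\A\to[1,\lambda]$ and a $q\times q$ stochastic
matrix $Q_v$ with $|\det Q_v|\ge\alpha$.
\end{definition}

A specification and a graph $G=(V,E)$ define a Markov random field $X$ with law
\begin{equation}\label{e:gibbs}
\mu_G(x)\propto\prod_{v\in V}\phi_v(x_v)\prod_{uv\in E}\psi_{uv}(x_u,x_v).
\end{equation}
Given $X$, the noisy readings $Y_v$ are independent with laws $Q_v(X_v,\cdot)$.
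The case $Q_v=I$ is allowed. For suitable $\alpha$ and $\lambda$ this covers all
Ising and Potts models with bounded external fields whose couplings, of either
sign, are bounded away from zero and infinity. The specification is arbitrary
and unknown to the algorithm, and all bounds are uniform in it. In particular
it may be random, independently of the graph.

Fix degrees $3\le d_v\le d$ with even sum and let $G$ be uniform among the
simple graphs with these degrees. In the \emph{configuration model} each vertex
$v$ has $d_v$ half-edges and these are matched uniformly at random. We use the
following standard facts~\cite{Bol,Wor}. Here $\cyc_g(G)$ is the number of
cycles of length at most $g$, and ``with high probability'' means with
probability $1-o(1)$.
\begin{itemize}
\item[(G1)] Conditioned on being simple, the configuration model is uniform. For
fixed $g$, it is simple and has girth greater than $g$ with probability bounded
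away from zero.
\item[(G2)] For fixed $s$, with high probability every subgraph with at most $s$
vertices is a \emph{pseudoforest}, that is, has at most one cycle in each
component.
\item[(G3)] For fixed $g$ we have $\E\cyc_g(G)=O(1)$.
\end{itemize}

Let $O_0$ contain each vertex with probability $p$, independently of the other
vertices and of $G$. The \emph{observed set} is any set $O$ with
$O_0\subseteq O\subseteq V$. It may depend on $G$, on $O_0$ and on the
specification. The algorithm receives $k$ independent samples of
$Y_O=(Y_v)_{v\in O}$. It is not told $O_0$.

Let $G_O$ be the graph obtained from $G$ by attaching to each $v\in O$ a new
leaf with label $v$. The vertices of $V$ are regarded as unlabeled. To know
$G_O$ is to know $G$ up to renaming the hidden vertices, which is all that one
can ask.

\begin{definition}
The error $\err(\G)$ of an estimate $\G$ is the least $w$ such that, after
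deleting at most $w$ vertices from each of $G_O$ and $\G$, the remaining graphs
are isomorphic by a label-preserving map.
\end{definition}

Our algorithm first replaces each reading, with probability $1/2$, by a uniform
symbol. From now on $Q_v$ denotes the resulting channel. Its entries are at
least $1/(2q)$ and $|\det Q_v|\ge2^{1-q}\alpha$, so $2qQ_v$ is admissible. Hence
$(X,Y_O)$ is a field of the form~\eqref{e:gibbs} on $G_O$, where the leaf with
label $v$ carries the spin $Y_v$ and its edge has potential $2qQ_v$.

We write $B_R(U)$ for the set of vertices of $G$ within distance $R$ of $U$, and
$G[B]$ for an induced subgraph. A ball of radius $j$ in $G_O$ has at most
$d^{j+1}$ vertices. Entropy $H$ and mutual information $I$ use natural
logarithms. The total variation distance $\tv$ from a law to a family of laws is
the infimum over the family. For two laws $P,P'$ of a pair $(\xi,\xi')$ we have
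\begin{equation}\label{e:cond}
\E_P\,\tv\big(P(\xi\in\cdot\mid\xi'),\,P'(\xi\in\cdot\mid\xi')\big)\le2\,\tv(P,P').
\end{equation}

\section{Lower Bound on Sample Complexity}
The counting argument of~\cite[Theorem~1]{BMS} adapts to approximate recovery.

\begin{theorem}\label{t:lower}
If $k\le\log n/(5\log q)$, then for every choice of $O$ and every estimator,
$P(\err(\G)\le n/(4d))=o(1)$.
\end{theorem}

\begin{proof}
We may assume that the estimator is deterministic. It has at most $2^nq^{nk}$
possible inputs. By (G1) the number of possible graphs $G$ is of order
$(2|E|-1)!!/\prod_vd_v!$, which is at least $n^{3n/2}e^{-O(n)}$.

Fix an output $\G$. If its error is at most $n/(4d)$, it has at most $3n$
vertices. Then $G$ is determined by a partial map from $V$ to $\G$ together with
the neighbor lists of at most $n/(4d)$ deleted vertices. This leaves at most
$(3n+1)^nn^{n/4}$ possibilities for $G$. The probability of success is
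therefore at most $q^{nk}n^{-n/4}e^{O(n)}=o(1)$.
\end{proof}

\section{Reconstruction}

\begin{theorem}\label{t:main}
There is a constant $\kappa$ such that for every integer $r\ge1$ there are
constants $g,C$ and an algorithm with the following property. Let
$p\ge n^{-1/C}$ and $k\ge C\log n$. With high probability over $(G,O_0)$, for
every $O\supseteq O_0$, the algorithm returns with probability at least $1-1/n$
a graph $\G$ with
\begin{equation}\label{e:main}
\err(\G)\le d^{\kappa r}\,\big|\{v\in V:\dist(v,O)>r\}\big|+C\cyc_g(G).
\end{equation}
Its running time is $O(kn^C)$.
\end{theorem}

\begin{corollary}\label{c:main}
Each of the following can be achieved with high probability, in polynomial time
and from $O(\log n)$ samples.
\begin{itemize}
\item[(a)] For fixed $p,\eta>0$ and $O=O_0$, an estimate with
$\err(\G)\le\eta n$.
\item[(b)] For fixed $r$, with $g,C$ as in Theorem~\ref{t:main} and
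$p\ge n^{-1/C}$, exact recovery of $G_O$, when $G$ is conditioned to have girth
greater than $g$ and every vertex is within distance $r$ of $O$.
\end{itemize}
\end{corollary}

\begin{proof}
For (a), choose $r$ with $d^{\kappa r}(1-p)^{2^r}<\eta/2$. By (G3), with high
probability all but $o(n)$ balls of radius $r$ are trees, and these have at least
$2^r$ vertices. Such a ball misses $O_0$ with probability at most
$(1-p)^{2^r}$. Given $G$, the number of balls missing $O_0$ has variance $O(n)$.
Now apply Chebyshev's inequality, (G3) and~\eqref{e:main}. In (b) the right side
of~\eqref{e:main} is zero, and by (G1) the conditioning preserves events of high
probability.
\end{proof}

\begin{remark}
For a $d$-regular graph the hidden vertices in (a) form a giant component
whenever $(1-p)(d-1)>1$. Since $\lambda$ is arbitrary, the field may be at low
temperature even after conditioning on all the observed spins.
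\end{remark}

The rest of this section proves Theorem~\ref{t:main}.
Subsection~\ref{s:local} collects facts about fields on pseudoforests.
Subsections~\ref{s:tuple} and~\ref{s:pin} show that suitable pins reduce $\mu_G$
locally to such a field. Subsection~\ref{s:find} finds pins from the data, and
Subsection~\ref{s:glue} assembles the graph.

\subsection{Local Models}\label{s:local}
A \emph{local model} on a subgraph $\Gamma$ of $G_O$ is a law of the
form~\eqref{e:gibbs} on $\Gamma$ with the true edge potentials and with
arbitrary vertex weights taking values in $[1,\lambda^{d+2}]$. Put
\[
\gamma=q^{-1}\lambda^{-2d-3},\qquad c=\alpha(\gamma^2/\lambda)^q .
\]
In a local model, given any other spins, each spin takes each value with
probability at least $\gamma$.

\begin{lemma}\label{l:decay}
Consider a local model on a pseudoforest, and vertex sets $U,W$ at distance at
least $R\ge1$. The conditional laws of $X_U$ given any two values of $X_W$ are
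within total variation distance $(1-\gamma^{2|U||W|})^R$.
\end{lemma}

\begin{proof}
For $0\le j<R$ let $D_j$ be the set of vertices at distance exactly $j$ from $U$
that are joined to $W$ by a path whose other vertices are at distance more than
$j$ from $U$. Prefixing a geodesic from $U$ gives a simple path from $U$ to $W$
with exactly one vertex at distance $j$. Two vertices of a pseudoforest are
joined by at most two simple paths, so $|D_j|\le2|U||W|$.

The set $D_j$ separates the vertices within distance $j$ of $U$ from
$D_{j+1}\cup\dots\cup D_{R-1}\cup W$. Hence
$X_W,X_{D_{R-1}},\dots,X_{D_0},X_U$ is a Markov chain. In each of its first $R$
steps all transition probabilities are at least $\gamma^{2|U||W|}$, so each of
these steps contracts total variation by a factor $1-\gamma^{2|U||W|}$.
\end{proof}

Let $P_{uv}$ be the $q\times q$ matrix of the joint law of the spins at $u$ and
$v$. Define
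\[
\Phi(uv)=|\det P_{uv}|,\qquad \Phi(uv|wz)=\Phi(uv)\Phi(wz).
\]
For four leaves of a tree, $uv|wz$ is a \emph{split} if the path from $u$ to $v$
is disjoint from the path from $w$ to $z$. The next lemma is a quantitative form
of the test in~\cite{Steel}.

\begin{lemma}\label{l:det}
Consider a local model on a pseudoforest $\Gamma$.
\begin{itemize}
\item[(a)] If $u,v$ are at distance at least $j$, then
$\Phi(uv)\le(1-\gamma^2)^j$.
\item[(b)] If $\Gamma$ is a tree and $u,v$ are at distance at most $j$, then
$\Phi(uv)\ge\gamma^qc^j$.
\item[(c)] Let $\Gamma$ be a tree and let $u,v,w,z$ be distinct leaves at mutual
distance at most $t$. If $uv|wz$ is a split, then $\Phi(uv|wz)$ exceeds both
$\Phi(uw|vz)$ and $\Phi(uz|vw)$ by at least $\gamma^{2q+1}c^{2t}$. If there is
no split, the three values are equal.
\end{itemize}
\end{lemma}

\begin{proof}
If the rows of a stochastic matrix are pairwise within total variation distance
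$\theta$, it contracts the $\ell_1$ norm of signed measures of mass zero by a
factor $\theta$. Its determinant therefore has absolute value at most $\theta$.
With Lemma~\ref{l:decay} this proves (a).

Now let $\Gamma$ be a tree. Put $\pi_v=\prod_{a\in\A}P(X_v=a)\in[\gamma^q,1]$
and $\chi(u,v)=\Phi(uv)/\sqrt{\pi_u\pi_v}$. By the Markov property $\chi$ is
multiplicative along paths. Let $uv$ be an edge. Then $\chi(u,v)^2$ is the
product of the absolute determinants of the two transition matrices across it,
so $\chi(u,v)\le1-\gamma$. Also $P_{uv}(a,b)=f(a)\psi_{uv}(a,b)f'(b)$ for some
positive $f,f'$, and $P_{uv}(a,a)\ge\gamma^2$ gives
$f(a)f'(a)\ge\gamma^2/\lambda$. Hence $\chi(u,v)\ge\Phi(uv)\ge c$, which
proves (b).

If $uv|wz$ is a split and the path connecting its two sides has ends $x\ne y$,
multiplicativity gives
\[
\Phi(uw|vz)=\Phi(uz|vw)=\chi(x,y)^2\,\Phi(uv|wz)\le(1-\gamma)\Phi(uv|wz).
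\]
By (b), $\Phi(uv|wz)\ge\gamma^{2q}c^{2t}$. If there is no split, the same
identities hold with $x=y$ and $\chi(x,x)=1$. This proves (c).
\end{proof}

\subsection{Decoupling a Random Tuple}\label{s:tuple}
The next lemma applies to any distribution on $\A^V$. With boundedly many
uniformly random pins, a random tuple of spins is nearly independent except with
a small constant probability. We need a failure probability that is an
arbitrarily large power of $1/n$. We obtain it by choosing the pins adaptively
and allowing a few exceptional members of the tuple. It is essential that the
number of exceptions does not depend on the length of the tuple.

\begin{lemma}\label{l:tuple}
Let $m,h\ge1$ be integers and let $\delta>0$. There is $L_0=L_0(m,\delta)$ such
that the following holds. Let $X$ be any random element of $\A^V$ and let
$T_0,F_0\subseteq V$ with $|F_0|\le\sqrt n$. Let $e_1,\dots,e_m$ be random
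subsets of $V$ of size at most two such that
\begin{equation}\label{e:spread}
P\big(e_j\cap F\ne\emptyset\bigm|(e_i)_{i\ne j}\big)\le2d|F|/n
\qquad\text{for all $j$ and all $F\subseteq V$.}
\end{equation}
Then from $e_1,\dots,e_m$ and independent randomness one can construct
$T_1\subseteq V\setminus F_0$ with $|T_1|\le L_0$ and
$\Delta\subseteq\{1,\dots,m\}$ such that:
\begin{itemize}
\item[(a)] for every outcome of the construction and every $j\notin\Delta$,
\[
I\big(X_{e_j};(X_{e_i})_{i\ne j}\bigm|X_{T_0\cup T_1}\big)\le2\delta;
\]
\item[(b)] $P(|\Delta|>2h)=O(n^{-h/2})$, with a constant depending only on
$m,h,\delta,d,q$;
\item[(c)] $P(T_1\cap W\ne\emptyset\mid e_1,\dots,e_m)\le L_0|W|/\sqrt n$ for
every $W\subseteq V$.
\end{itemize}
Mutual information is computed over $X$, with the sets held fixed.
\end{lemma}

\begin{proof}
Let $K=\lceil2m\log q/\delta\rceil$, let $\ell_i=2m(1+K)^{m-1-i}$ for
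$0\le i<m$, and put $L_0=\ell_0$. Then
\begin{equation}\label{e:ell}
\ell_i=2m+K\sum_{i<i'<m}\ell_{i'} .
\end{equation}
We maintain a set $T_1$ of pins, initially empty, and a forbidden set $F$,
initially $F_0$. We reveal the sets $e_j$ one at a time, starting with $e_1$.
There are rounds $i=1,\dots,m-1$. At the start of round $i$ exactly $i$ sets have
been revealed; let $J_i$ be their union. During this round call $Z$
\emph{informative} if
\[
Z\subseteq V\setminus F,\qquad |Z|\le\ell_i,\qquad
I(X_{J_i};X_Z\mid X_{T_0\cup T_1})>\delta .
\]
The round has three steps.
\begin{enumerate}
\item While there are $\lceil\sqrt n\rceil$ pairwise disjoint informative sets,
take the first such family in a fixed order and add a uniformly random member
of it to $T_1$.
\item Take the first maximal family of pairwise disjoint informative sets and
add its union to $F$. After this no set is informative.
\item If some unrevealed $e_j$ meets $F$, reveal the first such set and call the
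round a \emph{hit}. Otherwise reveal the first unrevealed set and call the round
a \emph{miss}.
\end{enumerate}
Each addition in step 1 lowers $H(X_{J_i}\mid X_{T_0\cup T_1})\le2m\log q$ by
more than $\delta$, so a round has at most $K$ additions. By~\eqref{e:ell},
$|T_1|\le L_0$ and $|F|\le(1+L_0)\sqrt n$ throughout. There are at most $L_0$
additions in all, and each meets a given set $W$ with conditional probability at
most $|W|/\sqrt n$. This proves (c).

Suppose that round $i$ is a miss. Let $T^{(i)}$ be the value of $T_0\cup T_1$
at the end of that round, let $T$ be its final value, and let $J_i'$ be the union
of the $m-i$ sets unrevealed at the start of the round. The set
$J_i'\cup(T\setminus T^{(i)})$ avoids the forbidden set as it stood after step 2.
By~\eqref{e:ell} it has size at most $\ell_i$. It was not informative at that
moment, so the chain rule gives
\begin{equation}\label{e:cut}
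I(X_{J_i};X_{J_i'}\mid X_T)\le
I(X_{J_i};X_{J_i'},X_{T\setminus T^{(i)}}\mid X_{T^{(i)}})\le\delta .
\end{equation}
Regard $i=0$ and $i=m$ as misses, with $J_0=J_m'=\emptyset$. Put $j$ in $\Delta$
if $e_j$ is the $i$th set revealed and round $i-1$ or round $i$ is a hit. If
neither is a hit, the chain rule bounds the information in (a) by
\[
I(X_{e_j};X_{J_{i-1}}\mid X_T)+I(X_{e_j};X_{J_i'}\mid X_{J_{i-1}},X_T).
\]
By~\eqref{e:cut} for rounds $i-1$ and $i$, each term is at most $\delta$. This
proves (a).

If $|\Delta|>2h$ there are at least $h$ hits. Fix the independent randomness, an
order of revelation, and a choice of $h$ rounds. Run the procedure with this
order imposed in step 3. Then $F$ after step 2 of round $i$ is a function of the
first $i$ sets in the order. By~\eqref{e:spread}, the probability that the next
set meets $F$ in each of the chosen rounds is at most
$(2d(1+L_0)/\sqrt n)^h$. A union bound over the at most $m!\,2^m$ choices
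proves (b).
\end{proof}

\subsection{Pinning Around Every Set of Vertices}\label{s:pin}
Let $\mathcal M_R(U)$ be the set of laws of $X_U$ under local models on
$G[B_R(U)]$ whose vertex weights take values in $[1,\lambda^{d+1}]$.

\begin{theorem}\label{t:pin}
For all integers $s,\rho\ge1$ and all $\eps>0$ there are constants $R\ge\rho$
and $L$ such that with high probability $G$ has the following property. For
every nonempty $U\subseteq V$ with $|U|\le s$ there is a list of at least
$n^{1/5}$ pairwise disjoint, possibly empty, sets
$T\subseteq V\setminus B_R(U)$, each of size at most $L$ and satisfying
\begin{equation}\label{e:pin}
\E\,\tv\big(\mu_G(X_U\in\cdot\mid X_T),\,\mathcal M_R(U)\big)\le\eps .
\end{equation}
The expectation is over $X_T$.
\end{theorem}

\begin{remark}
A single such set is trivial to find, since one can pin all the outside
neighbors of $B_R(U)$. But most of those vertices are hidden. The point is that
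the number of disjoint choices is huge compared with their size, so that some of
them are observed.
\end{remark}

\begin{proof}
Put $h=2s+2$ and choose $R\ge\rho$ with $(1-\gamma^{4sh})^R\le\eps/2$. We work
in the configuration model. We extend~\eqref{e:gibbs} to multigraphs by using
one factor for each edge and setting $\psi_{vv}\equiv1$.

Fix $U$, let $B=B_R(U)$, and condition on the matched pairs of half-edges inside
$B$. By (G1) and (G2) it is enough to treat the case where $G[B]$ is a simple
pseudoforest, and to show that the conclusion then fails for $U$ with
conditional probability $O(n^{-s-1})$. A union bound over $U$ finishes the
proof.

Let $m\le sd^{R+1}$ be the number of remaining half-edges of $B$. If $m=0$ we
may take $T=\emptyset$, so assume $m\ge1$. These half-edges belong to vertices
$b_1,\dots,b_m$, not necessarily distinct, at distance exactly $R$ from $U$. The
rest of the matching is uniform subject to matching these $m$ half-edges to
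half-edges outside $B$. Write $b_ja_j$ for the resulting boundary edges. The
number of \emph{outer} edges, those with both ends outside $B$, is the same for
all such matchings and is at least $n$. Choose $\delta>0$ so that
$\lambda^{6m}\sqrt{m\delta}\le\eps/2$.

\medskip\noindent\emph{Step 1: switching.}
Choose a uniformly random sequence of $m$ distinct outer edges with uniformly
random orientations, $f_j=(c_j,z_j)$. Form $G'$ by re-pairing half-edges so that,
for every $j$,
\[
b_ja_j\ \text{ and }\ c_jz_j\qquad\text{are replaced by}\qquad
b_jc_j\ \text{ and }\ e_j=(a_j,z_j).
\]
The map $(G,f)\mapsto(G',e)$ is an involution of a finite set on which $(G,f)$
is uniform. Hence, given $G'$, the sequence $e$ is a uniformly random sequence
of distinct oriented outer edges of $G'$. In particular the vertex sets of the
$e_j$ satisfy~\eqref{e:spread}.

Write $\mu=\mu_G$ and $\mu'=\mu_{G'}$. Given $G'$, apply Lemma~\ref{l:tuple} to
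$\mu'$ with $F_0=B$ and $T_0=\{c_1,\dots,c_m\}$. Note that $T_0$ is determined
by $G'$. Set
\[
T=T_1\cup\{c_1,\dots,c_m\}\cup\{z_1,\dots,z_m\}.
\]
This set avoids $B$ and its size is bounded by a constant $L$. In the next two
steps we show that it satisfies~\eqref{e:pin} whenever $|\Delta|\le2h$.

\medskip\noindent\emph{Step 2: the boundary spins are nearly independent.}
By Lemma~\ref{l:tuple}(a) and the chain rule, under $\mu'$ we have
\[
I\big(X_{a_j};(X_{a_i})_{i\ne j}\bigm|X_T\big)\le2\delta
\qquad\text{for }j\notin\Delta .
\]
Let $\xi$ be the law of $(X_{a_1},\dots,X_{a_m})$ under $\mu'$ given
$X_T=x_T$. Let $\bar\xi$ be the product of its marginals on the single
coordinates $j\notin\Delta$ and its marginal on the block $\Delta$. By the chain
rule the mean relative entropy of $\xi$ with respect to $\bar\xi$ is at most
$2m\delta$. Pinsker's inequality gives
\begin{equation}\label{e:xi}
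\E_{\mu'}\,\tv(\xi,\bar\xi)\le\sqrt{m\delta}.
\end{equation}

\medskip\noindent\emph{Step 3: the law inside $B$.}
The two measures are related by
\begin{equation}\label{e:tilt}
\mu(x)\propto\mu'(x)\prod_{j=1}^m
\frac{\psi_{b_ja_j}(x_{b_j},x_{a_j})\,\psi_{c_jz_j}(x_{c_j},x_{z_j})}
{\psi_{b_jc_j}(x_{b_j},x_{c_j})\,\psi_{a_jz_j}(x_{a_j},x_{z_j})} ,
\end{equation}
and so $\mu\le\lambda^{4m}\mu'$. Let $\Psi_B(x_B)$ be the product of the vertex
and edge potentials of $G[B]$. The set $T$ contains all the outside neighbors of
$B$ in $G'$. So under $\mu'$, given $X_T=x_T$, the vector $X_B$ is independent of
the spins outside $B$, and its law is proportional to
$\Psi_B(x_B)\prod_j\psi_{b_jc_j}(x_{b_j},x_{c_j})$. Substituting
in~\eqref{e:tilt} gives the exact formula
\begin{equation}\label{e:exact}
\mu(x_B\mid x_T)\propto\Psi_B(x_B)\sum_{y\in\A^m}\xi(y)\prod_{j=1}^m
\frac{\psi_{b_ja_j}(x_{b_j},y_j)}{\psi_{a_jz_j}(y_j,x_{z_j})} .
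\end{equation}
Let $\bar\nu$ be the law on $\A^B$ obtained by putting $\bar\xi$ in place of
$\xi$ in~\eqref{e:exact}. The product in~\eqref{e:exact} lies in
$[\lambda^{-m},\lambda^m]$. Hence this substitution changes each weight by a
relative amount at most $\lambda^{2m}\tv(\xi,\bar\xi)$, and it changes the
normalized law by at most the same amount in total variation. By~\eqref{e:xi},
\begin{equation}\label{e:half}
\E_\mu\,\tv\big(\mu(X_B\in\cdot\mid X_T),\bar\nu\big)
\le\lambda^{6m}\sqrt{m\delta}\le\eps/2 .
\end{equation}

Since $\bar\xi$ is a product,
\[
\bar\nu(x_B)\propto\Psi_B(x_B)\,w_\Delta\big((x_{b_j})_{j\in\Delta}\big)
\prod_{j\notin\Delta}w_j(x_{b_j}),
\]
where $w_\Delta$ is positive and each $w_j$ is a convex combination of the
columns of $\psi_{b_ja_j}$. Let $\nu$ be the law obtained by omitting
$w_\Delta$. It is a local model on $G[B]$ with vertex weights in
$[1,\lambda^{d+1}]$. The laws $\nu$ and $\bar\nu$ agree conditionally on the
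spins at $\{b_j:j\in\Delta\}$, a set of at most $2h$ vertices at distance $R$
from $U$. By Lemma~\ref{l:decay} their marginals on $U$ are within
$(1-\gamma^{4sh})^R\le\eps/2$. Together with~\eqref{e:half} this
proves~\eqref{e:pin}.

\medskip\noindent\emph{Step 4: many disjoint sets.}
By Lemma~\ref{l:tuple}(b), $P(|\Delta|>2h)=O(n^{-s-1})$. By Markov's inequality,
except with probability $O(n^{-s-1})$ the graph $G$ satisfies
$P(|\Delta|>2h\mid G)\le1/2$. Fix such a $G$, and let $W$ be any set of at most
$n^{1/4}$ vertices. The edges $f_j$ are uniform given $G$, and
Lemma~\ref{l:tuple}(c) holds given $(G',e)$, which determines $G$. Therefore
\[
P(T\cap W\ne\emptyset\mid G)\le 2dm|W|/n+L_0|W|/\sqrt n<1/2 .
\]
So some outcome $T$ avoids $W$ and satisfies~\eqref{e:pin}, a property that
depends only on $G$, $U$ and $T$. Taking $W$ to be the union of the sets found so
far, we obtain at least $n^{1/4}/L\ge n^{1/5}$ pairwise disjoint sets.
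\end{proof}

\subsection{Finding Pins from Noisy Observations}\label{s:find}
The algorithm cannot recognize the sets of Theorem~\ref{t:pin} and never sees
their spins without noise. We show that it does not need to. For $A\subseteq O$
let $\mathcal L_\rho(A)$ be the set of laws of $Y_A$ under local models on
pseudoforests $\Gamma\subseteq G_O$ that contain $G[B_\rho(A)]$ and the leaf
edges at $A$.

\begin{proposition}\label{p:find}
For every $\eps>0$ and integer $\rho\ge1$ there are a constant $C$ and a
procedure running in time $O(kn^C)$ such that the following holds. Let
$p\ge n^{-1/C}$ and $k\ge C\log n$. With high probability over $(G,O_0)$, for
every $O\supseteq O_0$, with probability at least $1-1/(2n)$ the procedure
returns for all nonempty $A\subseteq O$ with $|A|\le4$ a set
$S=S(A)\subseteq O\setminus A$ such that $|S|\le C$ and
\begin{equation}\label{e:find}
\E\,\tv\big(P(Y_A\in\cdot\mid Y_S),\,\mathcal L_\rho(A)\big)\le5\eps .
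\end{equation}
\end{proposition}

\begin{proof}
Let $R(s)$ and $L(s)$ be given by Theorem~\ref{t:pin} for $s,\rho,\eps$. By
Cramer's rule $\|Q_v^{-1}\|_{\infty\to\infty}\le\Lambda:=q2^q/\alpha$. Put
$M(s)=\lceil\Lambda^{2L(s)}/\eps^2\rceil$ and $f(s)=M(s)L(s)$.

The procedure starts with $S=\emptyset$. Let $\widehat I$ denote empirical
mutual information. While there is a set $S'\subseteq O\setminus(A\cup S)$ with
\[
|S'|\le f(|S|+4)\qquad\text{and}\qquad
\widehat I(Y_A;Y_{S'}\mid Y_S)>\eps^2,
\]
it adds $S'$ to $S$. Each addition lowers the empirical conditional entropy of
$Y_A$ by more than $\eps^2$, so there are at most $4\eps^{-2}\log q$ additions.
Hence $|S|+|S'|+4$ is always bounded by a constant $s^*$, and the running time
is polynomial.

By Hoeffding's inequality and a union bound, $O(\log n)$ samples suffice to
estimate all marginals on at most $s^*$ vertices to any fixed accuracy with
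probability $1-1/(2n)$. Mutual information is a uniformly continuous function of
these marginals. We may therefore assume that the final set $S$ satisfies
\begin{equation}\label{e:sat}
I(Y_A;Y_{S'}\mid Y_S)\le2\eps^2
\quad\text{whenever }S'\subseteq O\setminus(A\cup S),\ |S'|\le f(|S|+4).
\end{equation}

With high probability Theorem~\ref{t:pin} applies for every $s\le s^*$, and by
(G2) the graphs $G[B_{R(s)}(U)]$ in it are pseudoforests. Fix the lists as
functions of $G$, and take $C\ge10\max_{s\le s^*}L(s)$. The sets in a list are
contained in $O_0$ independently, each with probability at least $n^{-1/10}$. By
the Chernoff bound and a union bound, with high probability every list has at
least $M(s)$ members contained in $O_0$.

Now fix $A$ and put $U=A\cup S$, $s=|S|+4$, $L=L(s)$ and $M=M(s)$. Let
$T_1,\dots,T_M\subseteq O_0$ be members of the list for $U$ and $s$. Take a local
model as in the definition of $\mathcal M_{R(s)}(U)$, attach the leaves at $U$,
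and condition on $Y_S$. This multiplies the vertex weights on $S$ by factors in
$[1,\lambda]$, so the resulting law of $Y_A$ lies in $\mathcal L_\rho(A)$.
Applying the channels does not increase total variation. Thus~\eqref{e:pin}
and~\eqref{e:cond} give, for every $i$,
\begin{equation}\label{e:withT}
\E\,\tv\big(P(Y_A\in\cdot\mid Y_S,X_{T_i}),\,\mathcal L_\rho(A)\big)\le2\eps .
\end{equation}
By the triangle inequality it remains to show that
\[
\tau_i:=\E\,\tv\big(P(Y_A\in\cdot\mid Y_S,X_{T_i}),\,P(Y_A\in\cdot\mid Y_S)\big)
\le3\eps
\]
for some $i$. The idea is that the noise averages out over the $M$ disjoint
sets.

Let $Y_A'$ be drawn from $P(Y_A\in\cdot\mid Y_S)$, independently of everything
else given $Y_S$. By the definition of total variation there are functions $F_i$
with values in $[0,1]$ such that
\[
\tau_i=\E F_i(Y_A,Y_S,X_{T_i})-\E F_i(Y_A',Y_S,X_{T_i}).
\]
Let $\widetilde F_i$ be obtained by applying $\bigotimes_{v\in T_i}Q_v^{-1}$ to
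the last argument of $F_i$. Then $|\widetilde F_i|\le\Lambda^L$. Let $y$ stand
for either $Y_A$ or $Y_A'$. Given $(X,Y_U,Y_A')$, the variables
$\widetilde F_i(y,Y_S,Y_{T_i})$ are independent, with means
$F_i(y,Y_S,X_{T_i})$. Let $\widetilde F$ be their average, truncated to $[0,1]$.
It is a function of $(y,Y_S,Y_{S'})$, where $S'=\bigcup_iT_i$, and by the
variance bound
\[
\E\Big|\widetilde F(y,Y_S,Y_{S'})-\frac1M\sum_iF_i(y,Y_S,X_{T_i})\Big|
\le\frac{\Lambda^L}{\sqrt M}\le\eps .
\]
The relative entropy of the law of $(Y_A,Y_S,Y_{S'})$ with respect to that of
$(Y_A',Y_S,Y_{S'})$ equals $I(Y_A;Y_{S'}\mid Y_S)$. Since $|S'|\le f(s)$,
\eqref{e:sat} and Pinsker's inequality show that these two laws are within total
variation distance $\eps$. Hence $\frac1M\sum_i\tau_i\le3\eps$, as required.
\end{proof}

\subsection{Assembling the Graph}\label{s:glue}

\begin{proof}[Proof of Theorem~\ref{t:main}]
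Distances are now taken in $G_O$, except that $\dist(v,O)$ keeps its meaning in
$G$. Choose an integer $\kappa_0\ge1$ with
$(1-\gamma^2)^{\kappa_0}\le\gamma^qc/4$, and set
\[
t_1=4r+4,\qquad t_2=2\kappa_0t_1+1,\qquad
t_3=\kappa_0t_2+2\kappa_0t_1,\qquad t=2t_3 .
\]
Then $6t+3\le\kappa r$ for a constant $\kappa$ not depending on $r$. Put
$\zeta=\gamma^{2q+1}c^{2t}/8$ and $\eps=\zeta/25$. Choose $\rho\ge4t$ with
$(1-\gamma^{16})^\rho\le\eps$, and put $g=2(\rho+t)+1$. Call a vertex of $G_O$
\emph{clean} if the ball of radius $\rho+t$ around it induces a tree. A vertex
that is not clean is within distance $\rho+t$ of a cycle of length at most $g$.
So there are $O(\cyc_g(G))$ such vertices.

\medskip\noindent\emph{The tests.}
Run Proposition~\ref{p:find}. For each pair or quadruple $A$ of leaves and each
corresponding statistic $\Phi$ of Lemma~\ref{l:det}, let $\widehat\Phi$ be the
empirical version of
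\begin{equation}\label{e:stat}
\E\,\Phi\big[P(Y_A\in\cdot\mid Y_{S(A)})\big].
\end{equation}
Each value of $Y_S$ has probability at least $(2q)^{-|S|}$. After increasing the
number of samples by a constant factor, with probability $1-1/(2n)$ every
$\widehat\Phi$ is within $\eps$ of~\eqref{e:stat}. Assume this
and~\eqref{e:find}. Replacing the rows of a determinant one at a time shows that
each $\Phi$ is $4$-Lipschitz in total variation. So $\widehat\Phi$ is within
$21\eps$ of an average of values of $\Phi$ on $\mathcal L_\rho(A)$.

Suppose that the leaves in $A$ are at mutual distance at most $t$ and that one
of them, $u$, is clean. Let $\Gamma$ be a pseudoforest as in the definition of
$\mathcal L_\rho(A)$. The leaves lie in one component of $\Gamma$. If this
component has a cycle, the cycle leaves the ball of radius $\rho+t$ around $u$.
It then has an edge with both ends at distance at least $\rho$ from the leaves
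in $A$. Deleting that edge does not change the model conditionally on the spins
at its ends, so by Lemma~\ref{l:decay} it changes the law of $Y_A$ by at most
$\eps$. In this case $\widehat\Phi$ is therefore within $25\eps=\zeta$ of an
average of values of $\Phi$ under local models on \emph{trees} that contain the
geodesics between the leaves in $A$.

For $1\le j\le t$ and leaves $u,v$, write $u\sim_jv$ if $u=v$ or
$\widehat\Phi(uv)\ge\gamma^qc^j/2$. Declare $uv|wz$ a split if
$\widehat\Phi(uv|wz)$ exceeds the estimates for both other pairings by more
than $4\zeta$. The conclusions of Lemma~\ref{l:det} are linear inequalities in
the statistics, so they survive averaging. Since $\zeta<\gamma^qc^j/4$, we
obtain:
\begin{itemize}
\item[(T1)] If $u\sim_jv$, then $\dist(u,v)\le\kappa_0j$.
\item[(T2)] If $u$ is clean and $\dist(u,v)\le j$, then $u\sim_jv$.
\item[(T3)] For four clean leaves at mutual distance at most $t$, the split, or
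the absence of one, is declared correctly.
\end{itemize}

\medskip\noindent\emph{The estimator.}
We represent a vertex of $V$ by three leaves whose connecting paths meet there.
A \emph{name} is either a single leaf or a set of three leaves pairwise related
by $\sim_{t_1}$. By (T1) the members of a name are at mutual distance at most
$\kappa_0t_1$. If they are clean, the name has a well defined \emph{center},
which is the leaf itself or the median of the three leaves. The center is within
distance $\kappa_0t_1$ of each member.

Two names are \emph{close} if a member of one is related by $\sim_{t_2}$ to a
member of the other. By (T1) all their members are then at mutual distance at
most $t_3$. By (T2), names with equal or adjacent centers are close.

A tree with labeled leaves and no vertices of degree two is determined by its
splits of four leaves~\cite[Chapter~6]{SS}. So the splits among the members of
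two names determine whether their centers coincide. The splits among the
members of three names determine whether one center lies strictly between the
other two. The algorithm answers these questions from the declared splits, and
answers no if they are not consistent with a tree. It builds $\G$ as follows.
\begin{enumerate}
\item Call two close names equivalent if their centers are found to coincide.
The vertices of $\G$ are the classes of the transitive closure of this relation.
The class of a single leaf receives the label of that leaf.
\item Join two distinct classes if they contain close names $N$ and $N'$,
respectively, such that no name close to $N$ is found to have its center strictly
between the centers of $N$ and $N'$.
\end{enumerate}
This takes polynomial time.

\medskip\noindent\emph{Correctness.}
Let $D$ consist of the vertices that are not clean and the vertices $v\in V$ with
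$\dist(v,O)>r$. Call a vertex of $G_O$ \emph{good} if its distance from $D$
exceeds $t$.

We first show that a vertex $x$ which is good, or adjacent to a good vertex, is
the center of a name. This is clear for a leaf. If $x\in V$, walk $r+1$ steps
away from $x$ in $G$ through each of three distinct neighbors. None of the three
endpoints is in $D$, so each is within distance $r$ of an observed vertex, which
lies in the same branch at $x$. The three corresponding leaves are within
distance $2r+2$ of $x$, are clean, and have median $x$. By (T2) they form a name.

Let $N$ be a name with a good center $x$. All members of names close to $N$ are
within distance $t$ of $x$ and of each other. In particular they are clean, and
by (T3) every question about $N$ and names close to it is answered correctly. It
follows that the names with center $x$ form exactly one class $[x]$.

Let $x\ne y$ be good. If they are adjacent, their names are close and no center
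lies strictly between them, so $[x]$ and $[y]$ are joined. Conversely, suppose
that $[x]$ and $[y]$ are joined because of names $N,N'$, where $N$ has center
$x$, say. If $x$ and $y$ were not adjacent, the neighbor of $x$ on the path to
$y$ would be the center of a name close to $N$, a contradiction. Thus
$x\mapsto[x]$ is a label-preserving isomorphism from the subgraph of $G_O$
induced by the good vertices onto an induced subgraph of $\G$.

At most $d^{t+1}|D|$ vertices of $G_O$ are not good. Every vertex of $\G$
outside the image contains a name that either has a member in $D$ or has its
center within distance $t$ of $D$. All members of such a name are within
distance $2t$ of one vertex of $D$, so there are at most $d^{6t+3}|D|$ such
names. Hence $\err(\G)\le d^{\kappa r}|D|$, which gives~\eqref{e:main} for
large enough $C$.
\end{proof}

\section{Non-Identifiability and Open Questions}
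Some conditions on the graph are unavoidable. A hidden vertex of degree two can
be summed out, leaving a single edge with a positive nonsingular potential. This
is the reason for the minimum degree. Short cycles cause a similar problem.

\begin{example}
Consider the Ising model with no external field and coupling $\beta>0$. Suppose
that three hidden vertices of degree three form a triangle, and let
$x_1,x_2,x_3$ be the spins of their three distinct outside neighbors. Summing
over the triangle gives a function invariant under permutations and under a
global change of sign. It is proportional to
$1+\theta(x_1x_2+x_1x_3+x_2x_3)$ for some $0<\theta<1$. A single hidden vertex
joined to the three neighbors with coupling $\tanh^{-1}\sqrt\theta$ gives the
same function. By this classical star--triangle relation, no number of samples
can tell the triangle from a single vertex.
\end{example}

Three questions remain open. The first is whether the running time can be
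reduced to $n^{O(1)}$ with an absolute exponent, as was done for fully observed
models in~\cite{Bre}. The second is whether the error in
Corollary~\ref{c:main}(a) can be reduced to $O(1)$ in polynomial time. Some
vertices are then at distance of order $\log\log n$ from the observed set, and
our constants grow too fast with $r$ to reach them. The third is how much of the
randomness is needed. We used the randomness of $G$ for the switching and that
of $O_0$ to observe the pins, and we do not know whether either can be dropped.

\begin{thebibliography}{99}
\bibitem{AFKS} N.~Alon, E.~Fischer, M.~Krivelevich and M.~Szegedy. Efficient
testing of large graphs. \emph{Combinatorica} 20, 2000.
\bibitem{AV} A.~Anandkumar and R.~Valluvan. Learning loopy graphical models with
latent variables: efficient methods and guarantees. \emph{Ann. Statist.} 41,
2013.
\bibitem{BHY} R.~Bauerschmidt, J.~Huang and H.-T.~Yau. Local Kesten--McKay law
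for random regular graphs. \emph{Comm. Math. Phys.} 369, 2019.
\bibitem{BMV} A.~Bogdanov, E.~Mossel and S.~Vadhan. The complexity of
distinguishing Markov random fields. \emph{RANDOM}, 2008.
\bibitem{Bol} B.~Bollob\'as. A probabilistic proof of an asymptotic formula for
the number of labelled regular graphs. \emph{European J. Combin.} 1, 1980.
\bibitem{Bre} G.~Bresler. Efficiently learning Ising models on arbitrary graphs.
\emph{STOC}, 2015.
\bibitem{BB} G.~Bresler and R.-D.~Buhai. Learning restricted Boltzmann machines
with sparse latent variables. \emph{NeurIPS}, 2020.
\bibitem{BKM} G.~Bresler, F.~Koehler and A.~Moitra. Learning restricted
Boltzmann machines via influence maximization. \emph{STOC}, 2019.
\bibitem{BMS} G.~Bresler, E.~Mossel and A.~Sly. Reconstruction of Markov random
fields from samples: some observations and algorithms. arXiv:0712.1402, 2007.
\bibitem{CP1} A.~Coja-Oghlan and W.~Perkins. Bethe states of random factor
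graphs. \emph{Comm. Math. Phys.} 366, 2019.
\bibitem{CP2} A.~Coja-Oghlan and W.~Perkins. Spin systems on Bethe lattices.
\emph{Comm. Math. Phys.} 372, 2019.
\bibitem{ESSW} P.~L.~Erd\H os, M.~Steel, L.~Sz\'ekely and T.~Warnow. A few logs
suffice to build (almost) all trees (I). \emph{Random Structures Algorithms} 14,
1999.
\bibitem{Goel} S.~Goel. Learning restricted Boltzmann machines with arbitrary
external fields. arXiv:1906.06595, 2019.
\bibitem{GKK} S.~Goel, D.~Kane and A.~Klivans. Learning Ising models with
independent failures. \emph{COLT}, 2019.
\bibitem{HKM} L.~Hamilton, F.~Koehler and A.~Moitra. Information theoretic
properties of Markov random fields, and their algorithmic applications.
\emph{NIPS}, 2017.
\bibitem{KM} A.~Klivans and R.~Meka. Learning graphical models using
multiplicative weights. \emph{FOCS}, 2017.
\bibitem{MMS} A.~Moitra, E.~Mossel and C.~Sandon. Learning to sample from
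censored Markov random fields. \emph{COLT}, 2021.
\bibitem{Mon} A.~Montanari. Estimating random variables from random sparse
observations. \emph{European Trans. Telecommun.} 19, 2008.
\bibitem{Mos} E.~Mossel. Distorted metrics on trees and phylogenetic forests.
\emph{IEEE/ACM Trans. Comput. Biol. Bioinform.} 4, 2007.
\bibitem{RT} P.~Raghavendra and N.~Tan. Approximating CSPs with global
cardinality constraints using SDP hierarchies. \emph{SODA}, 2012.
\bibitem{SS} C.~Semple and M.~Steel. \emph{Phylogenetics}. Oxford University
Press, 2003.
\bibitem{Steel} M.~Steel. Recovering a tree from the leaf colourations it
generates under a Markov model. \emph{Appl. Math. Lett.} 7, 1994.
\bibitem{VMLC} M.~Vuffray, S.~Misra, A.~Lokhov and M.~Chertkov. Interaction
screening: efficient and sample-optimal learning of Ising models. \emph{NIPS},
2016.
\bibitem{Wor} N.~Wormald. Models of random regular graphs. In \emph{Surveys in
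Combinatorics}, Cambridge University Press, 1999.
\end{thebibliography}

\end{document}
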